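\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\cF}{\mathcal F}
\newcommand{\Fc}{\mathcal F^{\mathrm c}}
\newcommand{\Fb}{\mathcal F^{\mathrm b}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title{On the power of rank tests of independence\\ against arbitrary alternatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rank tests of independence are usually compared along selected families of alternatives, and the verdict depends on the family. This paper compares them against all continuous alternatives. For a dependent pair, let $N^*$ be the sample size needed by an oracle that knows the copula but not the margins. We construct a single distribution-free rank test, with a statistic computable in nearly linear time, that needs at most $(N^*)^{3/2}$ observations, up to logarithmic factors, whatever the continuous distribution. Neither smoothness nor absolute continuity is assumed. We prove that no test achieves a smaller exponent. For Chatterjee's rank correlation the exponent is exactly $6$. For Hoeffding's $D$, Blum--Kiefer--Rosenblatt's $R$, and Bergsma--Dassios--Yanagimoto's $\tau^*$ it is exactly $4$ over copula densities between $1/2$ and $3/2$; for $R$ and $\tau^*$ it lies between $4$ and $9/2$ in general. The main tool is a finite-sample bound, valid for every copula, on the total variation distance between the law of the ranks and their law under independence.
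\end{abstract}

\noindent{\bf Keywords:} Competitive testing; Copula; Independence test; Permuton; Rank correlation; Sample complexity.

\section{Introduction}

Suppose we observe $n$ independent copies of a pair $(X^{(1)},X^{(2)})$ with continuous distribution function $F$ and wish to test
\[
H_0:\ X^{(1)}\text{ is independent of }X^{(2)}.
\]
Rank tests are distribution-free under $H_0$, and several are consistent against very general alternatives. The classical ones use the $D$ of \citet{H48}, the $R$ of \citet{BKR}, or the $\tau^*$ of \citet{BD} and \citet{Y70}. A more recent one uses the coefficient $\xi_n$ of \citet{C21}, which estimates a measure due to \citet{DSS}. Which of these should one use, and how much power is lost by doing so?

\citet{SDH} studied this question for rotation and mixture alternatives at distance $n^{-1/2}$ from independence. There $D$, $R$, and $\tau^*$ are rate-optimal, while Chatterjee's test has trivial power; see also \citet{CB} and \citet{B22}. \citet{ADN} located the detection boundary of Chatterjee's test at $n^{-1/4}$. \citet{LH} and \citet{AD} obtained better boundaries for related statistics under Gaussian alternatives, and \citet{BG} compared the local efficiencies of pattern-based tests. For oscillating signals, however, simulations reverse the ordering of the tests \citep{C21,C22}. Minimax results \citep{BKS,ALMM} cover larger families, but they require a smoothness class and a distance to be chosen.

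We use a criterion that requires no such choice. For each dependent $F$, let $N^*(F)$ be the smallest sample size at which some rank test, which may be designed for this particular $F$, has prescribed level and power. A test has \emph{exponent} $\kappa$ if, roughly, $N^*(F)^{\kappa}$ observations suffice for it at every $F$. The criterion is borrowed from the competitive testing of \citet{A12}. They compared closeness tests for discrete distributions with the best test that is invariant under relabelling, and placed the optimal exponent for that problem between $7/6$ and $3/2$. We know of no earlier determination of such an exponent for rank tests. Our findings are as follows.
\begin{enumerate}[label=(\roman*)]
\item {\it The optimal exponent is $3/2$.} It is attained, over all continuous distributions, by a rank statistic that can be computed in $O(n\log^3n)$ time. No test, rank-based or not, does better.
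\item {\it Chatterjee's test has exponent $6$.}
\item {\it The tests based on $D$, $R$, and $\tau^*$ have exponent $4$} over copula densities between $1/2$ and $3/2$. Over all continuous distributions, the exponents of $R$ and $\tau^*$ lie in $[4,9/2]$.
\end{enumerate}
Thus the preference of \citet{SDH} for $R$ and $\tau^*$ survives a worst-case comparison over all alternatives. At the same time, all four established tests are polynomially far from what is possible.

The main difficulty is to bound the power of \emph{every} rank test against an arbitrary, possibly singular, copula. The counting lemma for permutons \citep{HKMRS} controls one pattern at a time, whereas a test may use all $n!$ of them. Theorem~\ref{thm:tv} shows that if any rank test detects the dependence, then an explicit quartic functional of the copula is large. Our test estimates that functional.

Several ingredients are known. Multiscale tables of ranks were used by \citet{HHKBG}, \citet{MM}, and \citet{Z19}, and unbiased quadratic statistics on sparse tables by \citet{CDVV}. The lower bound in (i) uses the mixture method of \citet{I87}. The proof of Theorem~\ref{thm:tv} uses symmetrization \citep{PG}, the dyadic decomposition behind the Rademacher--Menshov inequality, and a case of the inequality of \citet{F92}. Proofs not given in the text are in the appendix.

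\section{Rank correlations and independence tests}

\subsection{Established rank correlations}\label{sec:old}

Let $\Fc$ be the family of continuous bivariate distribution functions under which $H_0$ fails. Let $\Fb\subset\Fc$ consist of those whose copula has a density with values in $[1/2,3/2]$. The law of the ranks depends only on the copula. We therefore work with uniform margins, denote the pair by $(U,V)$ and its law by $P$, and write $\lambda$ for Lebesgue measure on $(0,1]^2$. Put
\[
\nu\equiv P-\lambda,\qquad \Delta(u,v)\equiv\pr(U\le u,V\le v)-uv,\qquad G(u,v)\equiv\pr(V\le v\mid U=u)-v .
\]
The correlation measures of interest are
\[
\xi\equiv6\int G^2\dd\lambda,\qquad D\equiv\int\Delta^2\dd P,\qquad R\equiv\int\Delta^2\dd\lambda,\qquad \tau^*=12D+24R .
\]
Chatterjee's coefficient is $\xi_n\equiv1-3\sum_{i<n}|r_{i+1}-r_i|/(n^2-1)$, where $r_i$ is the rank of the $V$ paired with the $i$th smallest $U$. Under $H_0$, $n^{1/2}\xi_n\to N(0,2/5)$ in distribution \citep{C21}.

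The coefficients $D_n$, $R_n$, and $\tau^*_n$ are the unbiased rank-based U-statistics, with bounded kernels, in Definitions~3--5 of \citet{SDH}. For $n\ge6$ they satisfy $\tau^*_n=12D_n+24R_n$ \citep{DHS}. Under $H_0$ each $\mu_n\in\{D_n,R_n,\tau_n^*\}$ is degenerate, and $n\mu_n$ converges in distribution to a weighted sum of centred chi-square variables \citep[Proposition~4]{SDH}. Let $q^\mu_{1-\alpha}$ be the $(1-\alpha)$-quantile of this limit, and $z_{1-\alpha/2}$ the standard normal quantile. The usual tests are
\[
T^{\xi}\equiv\one\{n^{1/2}|\xi_n|>(2/5)^{1/2}z_{1-\alpha/2}\},\qquad
T^{\mu}\equiv\one\{n\mu_n>q^\mu_{1-\alpha}\},\quad\mu\in\{D,R,\tau^*\}.
\]

\subsection{Sample sizes and the oracle}

Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. The symbols $c$ and $C$ denote positive constants that may change from line to line and depend at most on $\alpha$ and $\beta$.

\begin{definition}\label{def:N}
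For $F\in\Fc$, the \emph{oracle sample size} $N^*(F)$ is the least $n$ for which some, possibly randomized, rank test has level $\alpha$ and power at least $1-\beta$ at $F$. For a test $T$ defined for all sample sizes, $N_T(F)$ is the least $n$ from which on the power of $T$ at $F$ is at least $1-\beta$. The \emph{exponent} of $T$ over $\cF\subset\Fc$ is
\[
\kappa(T;\cF)\equiv\inf\Big\{\kappa:\ \sup_{F\in\cF}N_T(F)/N^*(F)^\kappa<\infty\Big\}.
\]
\end{definition}

We have $2\le N^*(F)<\infty$, since $T^R$ is consistent. An oracle that does not know the margins loses nothing by using only ranks. This follows from a Ramsey argument of the kind used by \citet{MSM} and \citet{DKN}.

\begin{proposition}[Reduction to ranks]\label{prop:ramsey}
Suppose an arbitrary test based on $n$ observations has level $\alpha$ for all continuous product distributions, and power at least $1-\beta$ at all continuous distributions with the same copula as $F$. Then $n\ge N^*(F)$.
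\end{proposition}

\subsection{A multiscale rank statistic and its computation}

A \emph{grid} consists, for each axis and each level $j\ge0$, of a partition of $(0,1]$ into $2^j$ intervals, each interval of level $j$ being the union of two of level $j+1$. The grid is \emph{regular} if all intervals of level $j$ have length in $[2^{-j-1},2^{-j+1}]$. The dyadic grid is an example. Let $\cQ_{j,j'}$ be the set of rectangles with a first side of level $j$ and a second side of level $j'$.

\begin{definition}\label{def:S}
For integers $p\ge2$ and $j,j'\ge p/2$, put $i=\min(2j-p,p)$, $i'=\min(2j'-p,p)$, and
\begin{equation}\label{eq:S}
S_{p,j,j'}\equiv2^{i+i'}\sum_{B\in\cQ_{i,i'}}s_B^2,\qquad s_B\equiv\sum_{Q\in\cQ_{j,j'},\,Q\subset B}\nu(Q)^2 .
\end{equation}
\end{definition}

The relation between $i$ and $j$ reflects the resolution of ranks. In a sample of size $n=2^p$, two observations at distance $2^{-i}$ are separated by about $n2^{-i}$ others. Their ranks therefore reveal their distance up to an error of order $(2^{-i}/n)^{1/2}$, which is $2^{-j}$ when $i=2j-p$.

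\begin{definition}\label{def:Lambda}
Let $n_1\equiv\lfloor n/9\rfloor$ and $q\equiv\lfloor\log_2\{n_1/(1+\log n_1)^2\}\rfloor$. Build levels $j\le q$ of a grid from the first $n_1$ observations, cutting each axis at their order statistics of ranks $\lfloor a(n_1+1)2^{-j}\rfloor$, $0<a<2^j$. Arrange the next $8n_1$ observations in four groups of $n_1$ couples $\{(U_l,V_l),(U_l',V_l')\}$. For group $t$ put
\[
Z_t(Q)\equiv n_1^{-1}\sum_{l}\{\one_Q(U_l,V_l)-\one_Q(U_l,V_l')\}.
\]
With sums over $B$ and $Q$ as in \eqref{eq:S}, define
\begin{gather*}
\widehat S_{p,j,j'}\equiv2^{i+i'}\sum_B\Big\{\sum_{Q\subset B}Z_1(Q)Z_2(Q)\Big\}\Big\{\sum_{Q\subset B}Z_3(Q)Z_4(Q)\Big\},\\
\Lambda_n\equiv\max\big\{2^p\widehat S_{p,j,j'}:\ 2\le p\le q,\ p/2\le j,j'\le q\big\}.
\end{gather*}
Set $\Lambda_n\equiv0$ if $n<9$ or $q<2$. The test $T^\Lambda$ rejects when $\Lambda_n$ exceeds its $(1-\alpha)$-quantile under $H_0$.
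\end{definition}

\begin{proposition}[Validity and computation]
The test $T^\Lambda$ is a rank test of level $\alpha$ for every $n$, and $\Lambda_n$ can be computed in $O(n\log^3n)$ time.
\end{proposition}
\begin{proof}
Membership in a cell is decided by comparisons within each coordinate. Hence $\Lambda_n$ is a function of the ranks and is distribution-free under $H_0$. There are $O(\log^3n)$ triples $(p,j,j')$. For each, the tables $Z_t$ have $O(n)$ nonzero entries, which radix sort groups in $O(n)$ time.
\end{proof}

\section{Power analysis}

Our main result determines the price of not knowing the alternative.

\begin{theorem}[Optimal exponent]\label{thm:main}\mbox{}
\begin{enumerate}[label=(\roman*)]
\item For every $F\in\Fc$,
\[
N_{T^\Lambda}(F)\le C\,N^*(F)^{3/2}\{1+\log N^*(F)\}^{C}.
\]
\item Let $T$ be any test, not necessarily based on ranks, whose rejection probability under $\lambda$ is at most $\alpha+o(1)$. For all large integers $K$ there is $F\in\Fb$ with
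\[
N^*(F)\le CK^2\qquad\text{and}\qquad N_T(F)\ge cK^3 .
\]
\end{enumerate}
In particular, the smallest possible exponent over $\Fc$, and over $\Fb$, is $3/2$, and $T^\Lambda$ attains it.
\end{theorem}

The established tests compare as follows.

\begin{theorem}[Exponents of the established tests]\label{thm:old}\mbox{}
\begin{enumerate}[label=(\roman*)]
\item $\kappa(T^\xi;\Fc)=\kappa(T^\xi;\Fb)=6$.
\item $\kappa(T^\mu;\Fb)=4$ for $\mu\in\{D,R,\tau^*\}$.
\item $4\le\kappa(T^\mu;\Fc)\le9/2$ for $\mu\in\{R,\tau^*\}$.
\end{enumerate}
\end{theorem}

All the lower bounds come from one family.

\begin{example}\label{ex}
Let $\ell,\ell'\le1$ be integer multiples of $w,w'>0$, respectively, and tile $(0,\ell]\times(0,\ell']$ by $w\times w'$ cells. Let $\psi(u,v)=\pm\sin(2\pi u/w)\sin(2\pi v/w')$ on this rectangle, with one sign per cell, and $\psi=0$ elsewhere. For $0<\epsilon\le1/2$, the copula with density $1+\epsilon\psi$ lies in $\Fb$ and satisfies
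\begin{equation}\label{eq:oracle}
N^*\le C\max\big\{(\epsilon^2\ell\ell')^{-1},\ \ell/w^2,\ \ell'/w'^2\big\}.
\end{equation}
We use three cases, indexed by an integer $K\ge2$.
\begin{enumerate}[label=(\Alph*)]
\item {\it Weak dependence everywhere:} $\ell=\ell'=1$, $w=w'=\epsilon=1/K$, and arbitrary signs. Here $N^*\le CK^2$.
\item {\it Oscillation in a joint tail:} $\ell=\ell'=K^{-2}$, $w=w'=K^{-3}$, $\epsilon=1/2$, and positive signs. Here $N^*\le CK^4$, while $D,R,\tau^*\le CK^{-16}$ and $\xi\le CK^{-10}$.
\item {\it Dependence in one tail of $X^{(2)}$:} $\ell=w=1$, $\ell'=w'=1/K$, $\epsilon=1/2$, and a positive sign. Here $N^*\le CK$, while $\xi\le CK^{-3}$.
\end{enumerate}
\end{example}

\begin{remark}[Local alternatives]\label{rmk:local}
The proof of Theorem~\ref{thm:main}(i) also applies when $T^\Lambda$ is run at level $\alpha/2$. Consider the test that rejects when $T^\Lambda$ or $T^{\tau^*}$ does, each at level $\alpha/2$. It has exponent $3/2$, and by Theorem~1(ii) of \citet{SDH} it is rate-optimal against their rotation and mixture alternatives. The two kinds of optimality are therefore compatible.
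\end{remark}

\begin{remark}[Combining the established tests]\label{rmk:comb}
A Bonferroni combination of $T^D$, $T^R$, $T^{\tau^*}$, and Chatterjee's test in both directions still has exponent at least $4$. All five have trivial limiting power in case (B) when $n=\lfloor K^\gamma\rfloor$ with $0<\gamma<16$; see Section~\ref{sec:pfold}.
\end{remark}

\begin{remark}[Known margins]
No finite exponent is possible against an oracle that also knows the margins. In case (A) with $\epsilon$ changed to $1/2$, such an oracle needs a bounded number of observations. By \eqref{eq:ingster} below, any single test needs at least $cK$ for some choice of signs.
\end{remark}

\section{The information in the ranks}

Let $\TV_n(P)$ be the total variation distance between the laws of the ranks of $n$ observations from $P$ and from $\lambda$. It bounds the difference between the power and the size of every rank test. For a given grid, put
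\[
\Psi_p\equiv\max\{S_{p,j,j'}:\ p/2\le j,j'\le3p\}.
\]

\begin{theorem}[Power of arbitrary rank tests]\label{thm:tv}
There is an absolute constant $C$ such that, for every copula $P$, every regular grid, and every $n=2^p$ with integer $p\ge2$,
\[
\TV_n(P)\le p^{C}\big(n\Psi_p^{1/4}+n^{-1}\big).
\]
\end{theorem}

We use the theorem in the following form. Given $F\in\Fc$, let $n=2^p$ be the least power of two that is at least $N^*(F)$ and at least a sufficiently large constant. Since $\TV_n$ is nondecreasing in $n$, we have $\TV_n(P)\ge1-\alpha-\beta$. Hence, for every regular grid,
\begin{equation}\label{eq:key}
n\le CN^*(F)\qquad\text{and}\qquad\Psi_p\ge\eta\,n^{-4},\quad\text{where }\eta\equiv cp^{-C}\le1 .
\end{equation}

The next result connects $\Psi_p$ with the established measures. Let $G_p$ be obtained from $G$ by averaging in $u$ over dyadic intervals of length $2^{-3p}$, and put $\xi^{(p)}\equiv6\int G_p^2\dd\lambda$.

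\begin{proposition}[Comparison of measures]\label{prop:compare}
For the dyadic grid, every copula, and $n=2^p$,
\begin{enumerate}[label=(\roman*)]
\item $n^4\Psi_p\le C\{n^3\xi^{(p)}+(n^3\xi^{(p)})^2\}$;
\item $\Psi_p\le C(R+pn^2R^{4/3})$, and $\Psi_p\le CR$ if $F\in\Fb$.
\end{enumerate}
\end{proposition}

\section{Discussion}

Table~\ref{tab} summarizes the results. Any dependence that can be found with $n$ observations, knowing its copula but not its margins, can be found with about $n^{3/2}$ observations knowing neither. The established rank correlations can need about $n^4$ or $n^6$.

\begin{table}[h]
\centering
\caption{Properties of the five tests. For the first two rows and the first four columns see \citet{SDH} and \citet{EZL}.}\label{tab}
\smallskip\small
\begin{tabular}{lccccc}
\toprule
&$\xi_n$&$D_n$&$R_n$&$\tau_n^*$&$\Lambda_n$\\
\midrule
Computation&$n\log n$&$n\log n$&$n\log n$&$n\log n$&$n\log^3n$\\
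Locally rate-optimal&no&yes&yes&yes&see Remark~\ref{rmk:local}\\
Exponent over $\Fb$&$6$&$4$&$4$&$4$&$3/2$\\
Exponent over $\Fc$&$6$&$\ge4$&$[4,9/2]$&$[4,9/2]$&$3/2$\\
\bottomrule
\end{tabular}
\end{table}

Some questions remain. We have not determined the exact exponent of $R$ and $\tau^*$ over $\Fc$, nor whether a logarithmic factor is needed in Theorem~\ref{thm:main}(i). The sample splitting in $\Lambda_n$ simplifies the analysis at the cost of constant factors, and we make no claim about its performance in small samples.

\appendix
\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:ramsey}}

Let $\varphi$ be the test function. For vectors $a,a'\in\mathbb N^n$, each with distinct entries, let $\bar\varphi(a,a')$ be the mean of $\varphi$ at the sample $(a_l+W_l,a'_l+W'_l)_{l\le n}$. Here all $W$'s are independent and uniform on $(0,1/2)$. Fix $M>n$ and $0<\delta<1/2$.

The product Ramsey theorem \citep{GRS} states that, for any finite colouring of the pairs of $n$-subsets of $\mathbb N$, there are two $M$-sets such that all pairs of their respective $n$-subsets have one colour. Colour a pair by the values of $\bar\varphi$ at its $(n!)^2$ orderings, rounded to precision $\delta$. We obtain $a(1)<\dots<a(M)$, $a'(1)<\dots<a'(M)$, and a rank test $\varphi_0$ with $|\bar\varphi-\varphi_0|\le\delta$ on these sets.

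Transform the first coordinate by the strictly increasing random map $u\mapsto a(\lceil Mu\rceil)+W_{\lceil Mu\rceil}+\delta u$, and the second likewise. Given the $W$'s, this preserves the copula and the continuity of the margins. With probability at least $1-n^2/M$, the $\lceil MU_l\rceil$ are distinct and so are the $\lceil MV_l\rceil$. On this event, the mean of $\varphi$ over the $W$'s is within $4n\delta$ of $\bar\varphi$. Thus $\varphi_0$ meets the level and power requirements up to an error $(4n+1)\delta+n^2/M$. Let $\delta\to0$ and $M\to\infty$, and use compactness of the set of rank tests. \qed

\subsection{Proof of Theorem~\ref{thm:tv}}

In this proof all constants are absolute. Since $p\ge2$, they can be absorbed into powers of $p$. We use the following form of the Cauchy--Schwarz inequality twice.

\begin{lemma}\label{lem:cs}
Let $T_1,\dots,T_k$ be finite real arrays such that each summation index occurs in exactly two of them, once in each. Then $|\sum\prod_aT_a|\le\prod_a\|T_a\|$, where $\|\cdot\|$ is the Euclidean norm.
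\end{lemma}
\begin{proof}
Summing the product of two arrays over all their common indices gives an array whose norm is at most the product of their norms. Iterate.
\end{proof}

{\bf Step I. Expansion of the likelihood ratio.}
Spread the mass $P(Q)$ uniformly over $Q$, for each $Q\in\cQ_{3p,3p}$. This does not change $\Psi_p$. The old and new samples can be coupled so that their ranks agree unless two observations share an interval of level $3p$ on some axis. That event has probability at most $2/n$. We may thus assume that $\nu$ has a density $g$ that is constant on these rectangles. Since the margins are uniform, $|g|\le2n^3$.

Let $m=2n$, and let $X_1,\dots,X_m$ be independent with law $\lambda$. Let $\cR_l$ be the $\sigma$-field generated by the ranks of the first $l$ of them. The likelihood ratio of the ranks is
\[
E\Big[\prod_{a\le n}\{1+g(X_a)\}\,\Big|\,\cR_n\Big]=1+\sum_{k=1}^nE(g_k\mid\cR_n),\qquad g_k\equiv\sum_{A\subset\{1,\dots,n\},\,|A|=k}\ \prod_{a\in A}g(X_a).
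\]
Put $Y_A=\prod_{a\in A}\{g(X_a)-g(X_{n+a})\}$. As $\int g\dd\lambda=0$, we have $E(g_k\mid\cR_n)=E(\sum_{|A|=k}Y_A\mid\cR_n)$. Its $L^2$ norm can only increase when $\cR_n$ is replaced by $\cR_m$.

Exchanging $X_a$ and $X_{n+a}$ preserves the joint law and the $\sigma$-field $\cR_m$, and changes the sign of $Y_A$ exactly when $a\in A$. Hence the variables $E(Y_A\mid\cR_m)$ are orthogonal. Expanding each $Y_A$ into $2^k$ products gives
\[
\TV_n(P)\le\sum_{k=1}^n2^k\binom nk^{1/2}M_k^{1/2},\qquad M_k\equiv\big\|E\{g(X_1)\cdots g(X_k)\mid\cR_m\}\big\|_2^2 .
\]
With $H\equiv\Psi_p^{1/2}+n^{-4}$, we shall prove that
\begin{equation}\label{eq:goal}
M_k\le(p^CknH)^k,\qquad1\le k\le n .
\end{equation}
Since $\binom nk\le(en/k)^k$, it follows that $\TV_n(P)\le\min\{1,\sum_{k\ge1}(p^CnH^{1/2})^k\}\le2p^CnH^{1/2}$, which gives the theorem.

{\bf Step II. Controlling measures.}
For $0\le i\le p$, let $j(i)=\lceil(p+i)/2\rceil$ and $w_i=2^{-j(i)-1}$. Then $w_i$ is of order $(2^in)^{-1/2}$ and $w_i\le2^{-i-1}$. Define the measures
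\[
\omega_{i,i'}\equiv n^{-4}\lambda+\sum_{j=j(i)}^{3p}\ \sum_{j'=j(i')}^{3p}\ \sum_{Q\in\cQ_{j,j'}}\nu(Q)^2\,\frac{\lambda(\,\cdot\,\cap Q)}{\lambda(Q)} .
\]
If $j\ge j(i)$, then $i\le\min(2j-p,p)$. By Cauchy--Schwarz, the expression in \eqref{eq:S} does not increase when $i$ and $i'$ are lowered. The triangle inequality therefore gives
\begin{equation}\label{eq:omega}
\Big\{2^{i+i'}\sum_{B\in\cQ_{i,i'}}\omega_{i,i'}(B)^2\Big\}^{1/2}\le Cp^2H .
\end{equation}

Let $\chi(x)=\min(1,n^{10}x)$. We claim that for arbitrary intervals $I,I'$ of lengths $|I|\le w_i$ and $|I'|\le w_{i'}$,
\begin{equation}\label{eq:rect}
\nu(I\times I')^2\le Cp^2\chi(|I|)\chi(|I'|)\,\omega_{i,i'}(I\times I').
\end{equation}
Indeed, $I$ is a disjoint union of at most two grid intervals of each level from $j(i)$ to $3p$, and at most two subintervals of intervals of level $3p$. The same holds for $I'$. So $I\times I'$ splits into at most $Cp^2$ pieces $A$. Each lies in a rectangle $Q$ occurring in $\omega_{i,i'}$ and satisfies $\nu(A)=\nu(Q)\lambda(A)/\lambda(Q)$, whence $\nu(A)^2\le\omega_{i,i'}(A)$. Cauchy--Schwarz gives \eqref{eq:rect} without the factors $\chi$. Moreover, $|g|\le2n^3$ gives $\nu(I\times I')^2\le4n^{10}|I||I'|\,\omega_{i,i'}(I\times I')$. The two bounds together imply \eqref{eq:rect}.

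{\bf Step III. The conditional density on one axis.}
The ranks of the first coordinates $u=(u_1,\dots,u_k)$ of $X_1,\dots,X_k$ are described by their ordering $\sigma$ and by the numbers $d=(d_0,\dots,d_k)$ of other observations in the $k+1$ gaps. Here $\sum_bd_b=m-k$, and each $(\sigma,d)$ has probability $(m-k)!/m!\le n^{-k}$. Let $t_b(u)=u_{\sigma(b+1)}-u_{\sigma(b)}$, with $u_{\sigma(0)}=0$ and $u_{\sigma(k+1)}=1$. Given $\cR_m$, the two axes are independent and $u$ has the Dirichlet density
\[
\gamma\prod_{b=0}^k\phi_{d_b}\{t_b(u)\},\qquad \phi_l(t)\equiv e^{-mt}\frac{(mt)^l}{l!}\one(t>0),\qquad\gamma\equiv m!\,e^mm^{k-m}\le3m^{k+1/2}.
\]

Let $J_z=(2^{-z-1},2^{-z}]$ for $0\le z<p$, and $J_p=(0,2^{-p}]$. A \emph{type} is a tuple $\tau=(\sigma,z_0,\dots,z_k)$ whose \emph{support} $\{u:t_b(u)\in J_{z_b}\text{ for all }b\}$ is nonempty. Let $f_{\tau,d}$ be the density above restricted to this support. Primes refer to the second axis. By Cauchy--Schwarz,
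\begin{equation}\label{eq:types}
M_k\le p^{Ck}\sum_{\tau,\tau'}M(\tau,\tau'),\qquad M(\tau,\tau')\equiv n^{-2k}\sum_{d,d'}\Big\{\int f_{\tau,d}(u)f_{\tau',d'}(v)\dd\nu^{\otimes k}\Big\}^2 .
\end{equation}

Let $\bar\phi_{l,z}(t)=\sup\{\phi_l(s):s\in J_z,\ |s-t|\le2w_z\}$, with $\sup\emptyset=0$. Then
\begin{equation}\label{eq:poisson}
\bar\phi_{l,z}\le C(2^z/n)^{1/2},\qquad\int\bar\phi_{l,z}(t)\dd t\le C/n,\qquad\sum_{l\ge0}\bar\phi_{l,z}(t)\le C .
\end{equation}
The first bound holds because $\phi_l(s)\le\min\{1,C(ms)^{-1/2}\}$. For the second, $\int\phi_l=1/m$, and the superlevel sets of $\phi_l\one_{J_z}$ are intervals, which the supremum lengthens by at most $4w_z$. For the third, $\sum_l|\phi_l'(s)|=\sum_l\phi_l(s)|l/s-m|\le(m/s)^{1/2}$. The integral of this bound over a subinterval of $J_z$ of length at most $4w_z$ is at most $C$.

Fix a type. Give the label $a=\sigma(b)$ the level $i_a=\max(z_{b-1},z_b)$. Call $\sigma(p),\sigma(2p),\dots,\sigma(hp)$ the \emph{anchors}, where $h=\lfloor k/p\rfloor$. They split the other labels into $h+1$ \emph{blocks}, each with fewer than $p$ members. We will locate the anchors exactly, so that only orderings within blocks have to be counted. The cost is a power of $n$ per anchor, which is harmless because
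\begin{equation}\label{eq:cheap}
n^h\le2^k .
\end{equation}

Let $\delta\le w_p$ be a power of two. Partition the range of $u_a$ into intervals of length $\delta$ if $a$ is an anchor, and of length $w_{i_a}$ otherwise. A \emph{brick} $\mathbf b$ is a product of such intervals that meets the support of $\tau$. Put
\[
F_d(\mathbf b)\equiv\gamma\prod_{b=0}^k\ \sup_{u\in\mathbf b}\,(\phi_{d_b}\one_{J_{z_b}})\{t_b(u)\}.
\]
Within a brick, $t_b$ varies by at most $2w_{z_b}$. Hence $F_d(\mathbf b)\le\gamma\prod_b\bar\phi_{d_b,z_b}\{t_b(u)\}$ for every $u\in\mathbf b$.

Since the gaps sum to one, some $b$ has $2^{z_b}\le k+1$. Apply the first bound in \eqref{eq:poisson} to this factor, which cancels the $m^{1/2}$ in $\gamma$. The other $k$ gaps are coordinates with unit Jacobian, and their counts determine $d$. The remaining bounds in \eqref{eq:poisson} thus yield
\begin{equation}\label{eq:schur}
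\sum_{\mathbf b}F_d(\mathbf b)\le C^k\delta^{-h}\prod_aw_{i_a}^{-1},\qquad n^{-k}\sum_dF_d(\mathbf b)\le C^k .
\end{equation}

The \emph{frame} $A(\mathbf b)=\prod_aA_a$ is the following subset of $\mathbf b$. For an anchor, $A_a$ is the side of $\mathbf b$. For any other label, it is the part of that side between the left end of the preceding anchor's side and the right end of the following anchor's side; missing anchors are replaced by $0$ and $1$. The frames are disjoint and cover the support of $\tau$.

{\bf Step IV. Integration over a pair of frames.}
Write $\omega_a=\omega_{i_a,i'_a}$. We claim that
\begin{equation}\label{eq:frame}
\Big|\int_{A(\mathbf b)\times A'(\mathbf b')}f_{\tau,d}\,f_{\tau',d'}\dd\nu^{\otimes k}\Big|\le p^{Ck}\delta^{h}F_d(\mathbf b)F'_{d'}(\mathbf b')\prod_a\omega_a(A_a\times A_a')^{1/2}.
\end{equation}
Write each unimodal factor $\phi_{d_b}\one_{J_{z_b}}$ as the integral of the indicators of its superlevel sets. On the frame, $f_{\tau,d}/F_d(\mathbf b)$ is then an average of indicators of sets on which each $t_b$ is confined to a subinterval of $(0,1]$. It suffices to treat one such set on each axis.

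The constraints on $t_0$ and $t_k$ only shrink sides of the frame. Up to null sets, each other constraint is a difference of two indicators $\one(u_a+s<u_{a'})$, where $a,a'$ are consecutive under $\sigma$ and $0\le s\le1$. Expanding the differences costs a factor $4^k$. Next, for $x,y\in(0,2]$,
\[
\one(x<y)=\sum_{l\ge0}\ \sum_{I}\one_{I^-}(x)\one_{I^+}(y),
\]
where $I$ runs over the dyadic subintervals of $(0,2]$ of length $2^{1-l}$, with left and right halves $I^-$ and $I^+$. Insert this into each of the $2(k-1)$ constraints, and fix the value of $l$ in each.

The integral becomes a sum $\sum\prod_aT_a$ as in Lemma~\ref{lem:cs}, with one index $I$ per constraint. The entries of $T_a$ are the $\nu$-masses of disjoint subrectangles of $A_a\times A'_a$. By \eqref{eq:rect},
\[
\|T_a\|^2\le Cp^2\chi(x_a)\chi(x'_a)\,\omega_a(A_a\times A_a'),
\]
where $x_a,x_a'$ bound the side lengths of these subrectangles.

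For an anchor take $x_a=\delta$. The anchors of both axes then contribute at most $(n^{10}\delta)^h\le C^k\delta^h$ to $\prod_a\|T_a\|$, by \eqref{eq:cheap}. For any other label, $x_a\le2^{-l}$ for each of its at most two constraints on that axis. Every constraint involves a non-anchor, because $p\ge2$. So every constraint contributes a factor $\chi(2^{-l})^{1/4}$. Since $\sum_l\chi(2^{-l})^{1/4}\le Cp$, summing over the values of $l$ proves \eqref{eq:frame}.

Now sum \eqref{eq:frame} over pairs of bricks, apply Cauchy--Schwarz with weights $F_d(\mathbf b)F'_{d'}(\mathbf b')$, and sum over $d,d'$ using \eqref{eq:schur}. The powers of $\delta$ cancel, and
\[
M(\tau,\tau')\le p^{Ck}\prod_a(w_{i_a}w_{i'_a})^{-1}\sum_{\mathbf b,\mathbf b'}\prod_a\omega_a(A_a\times A'_a).
\]
Let $\Gamma_\tau$ be the set of $u$ such that $|t_b(u)|\le2^{1-z_b}$ for all $b$, and every non-anchor coordinate is at least that of the preceding anchor and at most that of the following one. Points of a frame satisfy the first condition, and the second up to an error $\delta$. The frames are disjoint, so letting $\delta\to0$ gives
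\begin{equation}\label{eq:positive}
M(\tau,\tau')\le(p^Cn)^k\prod_a2^{(i_a+i_a')/2}\ \Big(\bigotimes_a\omega_a\Big)(\Gamma_\tau\times\Gamma_{\tau'}).
\end{equation}

{\bf Step V. Summation over types.}
Call a label \emph{pinned} if it is an anchor on at least one axis, and \emph{free} otherwise. Fix the positions of the at most $2h$ pinned points, with the anchors in increasing order on each axis. The anchors cut the square into $(h+1)^2$ rectangular \emph{tiles}. On $\Gamma_\tau\times\Gamma_{\tau'}$, each free point $a$ lies in the tile $L_a$ determined by its two blocks. We claim that the integral over the free points in \eqref{eq:positive} is at most
\begin{equation}\label{eq:free}
C^k\prod_{a\text{ free}}\Big\{\sum_{B\in\cQ_{i_a,i_a'}}\omega_a(B\cap L_a)^2\Big\}^{1/2}.
\end{equation}

To see this, let $a^*$ be a neighbour of $a$ under $\sigma$ across a gap with $z_b=i_a$; it may be an endpoint of $[0,1]$. Then $|u_a-u_{a^*}|\le2^{1-i_a}$, and $i_{a^*}\ge i_a$ if $a^*$ is a label. Iterating $a\mapsto a^*$ from a free label leads to an endpoint, to a pinned label, or to a \emph{mutual pair} of free labels that point to each other. The members of a mutual pair have equal levels.

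Let $I_a$ be the grid interval of level $i_a$ containing $u_a$. By regularity, $I_a$ has at most $C$ possible values once $I_{a^*}$, or the fixed position of $a^*$, is given. In particular, the serial numbers of the two intervals of a mutual pair differ by at most $C$. Given the intervals of all mutual pairs, there are at most $C^k$ choices for the rest. The same holds on the second axis.

The integral is at most the sum, over these choices, of $\prod_{a\text{ free}}\omega_a\{(I_a\times I_a')\cap L_a\}$. Bound the $a$th factor by its Euclidean norm in those of the indices $I_a,I_a'$ for which $a$ is not in a mutual pair. Then fix the difference of serial numbers in every mutual pair, at a further cost $C^k$. Each remaining index occurs in exactly two factors, and Lemma~\ref{lem:cs} gives \eqref{eq:free}.

For a tile $L$ put
\[
H(L)\equiv\max_{0\le i,i'\le p}\Big\{2^{i+i'}\sum_{B\in\cQ_{i,i'}}\omega_{i,i'}(B\cap L)^2\Big\}^{1/2}.
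\]
By \eqref{eq:omega}, $\sum_LH(L)^2\le p^CH^2$. Since $h+1\le k$, Cauchy--Schwarz gives
\begin{equation}\label{eq:tiles}
\sum_LH(L)\le p^CkH .
\end{equation}
For a pinned label use $2^{(i_a+i_a')/2}\le n$ and $\omega_a\le\omega_{0,0}$. By \eqref{eq:cheap}, \eqref{eq:positive}, and \eqref{eq:free},
\[
M(\tau,\tau')\le(p^Cn)^k\int\prod_{a\text{ free}}H(L_a)\prod_{a\text{ pinned}}\dd\omega_{0,0}(u_a,v_a).
\]

A pair of types is specified by the following data: the values $z_b,z_b'$, in at most $p^{Ck}$ ways; the two ordered lists of anchors and the blocks of the pinned labels, in at most $n^{4h}\le C^k$ ways; the two blocks of each free label; and the orderings within blocks, in at most $p^{2k}$ ways. Sum over the blocks of the free labels inside the integral. By \eqref{eq:tiles}, this gives at most $p^CkH$ per free label. Each pinned label then contributes the total mass of $\omega_{0,0}$, which is at most $Cp^2H$ by \eqref{eq:omega}. Together with \eqref{eq:types}, this proves \eqref{eq:goal}. \qed

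\subsection{Proof of Theorem~\ref{thm:main}(i)}

Let $n=2^p$ and $\eta$ be as in \eqref{eq:key}, and denote the sample size of $T^\Lambda$ by $N$. We show that the power is at least $1-\beta$ whenever
\begin{equation}\label{eq:q}
2^q\ge A\,n^{3/2}\eta^{-1/2},
\end{equation}
where $A$ is a large constant. This suffices because $2^q$ is of order $N/\log^2N$.

{\bf Step I. The grid.}
The length of an interval of level $1\le j\le q$ has a beta distribution with parameters $(a,n_1+1-a)$, where $|a-2^{-j}(n_1+1)|\le1$ and $a\ge\log^2n_1$. By Chernoff's bound and a union bound, the grid is regular up to level $q$ with probability at least $1-CN\exp(-c\log^2N)$, whatever the copula. This exceeds $1-\min(\alpha,\beta)/2$ when $A$ is large. Condition on such a grid, and extend it to a regular grid by bisection.

{\bf Step II. Mean and variance.}
This step applies to any triple $(p,j,j')$ in Definition~\ref{def:Lambda}, with $n=2^p$. Write $S$ and $\widehat S$ for the corresponding quantities. The vectors $Z_1,\dots,Z_4$ are independent with mean $\{\nu(Q)\}_Q$, so $E\widehat S=S$. Their covariance matrix is at most the diagonal matrix with entries $\sigma_Q^2=2(P+\lambda)(Q)/n_1$, in the positive semidefinite order.

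The variance of a multilinear form in independent vectors is a sum of quadratic forms in tensor products of their covariance matrices. It is therefore monotone in these matrices, and we may bound it as if all $Z_t(Q)$ were independent with variances $\sigma_Q^2$. Put $v_B=(\sum_{Q\subset B}\sigma_Q^4)^{1/2}$. In the independent case,
\[
E\Big\{\sum_{Q\subset B}Z_1(Q)Z_2(Q)\Big\}^2=s_B^2+2\sum_{Q\subset B}\nu(Q)^2\sigma_Q^2+v_B^2\le(s_B+v_B)^2 .
\]
Let $b=2^{-i-i'}\in[n^{-2},1]$, $x_B=b^{-1/2}s_B$, and $y_B=b^{-1/2}v_B$. Then $S=\sum_Bx_B^2$ and
\[
\var(\widehat S)\le\sum_B\{(x_B+y_B)^4-x_B^4\}\le C\sum_B(x_B^3y_B+y_B^4).
\]
Since $2^{-j-j'}\le b^{1/2}/n$, we have $\sum_{Q\subset B}\lambda(Q)^2\le Cb^{3/2}/n$. Writing $P+\lambda=\nu+2\lambda$, we obtain
\[
y_B\le CN^{-1}\big(n^{1/2}x_B^{1/2}+b^{1/4}n^{-1/2}\big).
\]
There are $1/b$ rectangles $B$, and hence
\begin{equation}\label{eq:var}
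\var(\widehat S)\le C\Big(\frac{n^{1/2}S^{7/4}}{N}+\frac{S^{3/2}}{n^{1/2}N}+\frac{n^2S}{N^4}+\frac1{n^2N^4}\Big).
\end{equation}

{\bf Step III. Critical value and power.}
Under $H_0$, $\Lambda_N$ is a maximum of at most $q^3$ variables, each with conditional mean zero and, by \eqref{eq:var}, variance at most $CN^{-4}$. By Step~I and Chebyshev's inequality, the critical value is at most $Cq^{3/2}N^{-2}\le C4^{-q}$.

Under $F$, return to the value of $p$ in \eqref{eq:key}. By \eqref{eq:q}, $p\le q$. Suppose $\max(j,j')>q$, and let $Q^*\in\cQ_{j\wedge q,\,j'\wedge q}$. Then $\lambda(Q^*)\le C2^{-q}n^{-1/2}$ and
\[
\sum_{Q\in\cQ_{j,j'},\,Q\subset Q^*}\nu(Q)^2\le(P+\lambda)(Q^*)^2\le2\nu(Q^*)^2+8\lambda(Q^*)^2 .
\]
The levels $i,i'$ are the same for $(j,j')$ and $(j\wedge q,j'\wedge q)$. Therefore
\[
S_{p,j,j'}\le8S_{p,j\wedge q,j'\wedge q}+C4^{-q}/n .
\]
By \eqref{eq:key} and \eqref{eq:q}, for large $A$ there are $j,j'\le q$ with $S=S_{p,j,j'}\ge\eta/(16n^4)$. For this triple, \eqref{eq:var} and $N\ge2^q$ give $\var(\widehat S)\le CS^2/A$. So with conditional probability at least $1-\beta/2$,
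\[
\Lambda_N\ge nS/2\ge\eta/(32n^3)\ge A^24^{-q}/32 .
\]
This exceeds the critical value when $A$ is large. \qed

\subsection{Proof of Example~\ref{ex}}

The function $\psi$ integrates to zero in each variable, so $1+\epsilon\psi$ is a copula density. Also $\int\psi^2\dd\lambda=\ell\ell'/4$, and $\psi$ is Lipschitz in $u$ and $v$ with constants $2\pi/w$ and $2\pi/w'$. The functions $\Delta$ and $G$ vanish outside $(0,\ell]\times(0,\ell']$, with $|\Delta|\le ww'$ and $|G|\le w'$. This gives the stated bounds on $D$, $R$, $\tau^*$, and $\xi$.

To prove \eqref{eq:oracle}, let $n$ be at least a large multiple of the maximum there. Let $\widehat F_1,\widehat F_2$ be the empirical margins of $n$ observations, and put $\widehat\psi(u,v)=\psi\{\widehat F_1(u),\widehat F_2(v)\}$. Since $E|\widehat F_1(u)-u|\le(u/n)^{1/2}$, and likewise for $\widehat F_2$,
\[
E\int|\widehat\psi-\psi||\psi|\dd\lambda\le2\pi\ell\ell'\big\{(\ell/n)^{1/2}/w+(\ell'/n)^{1/2}/w'\big\}.
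\]
Moreover, $\widehat\psi$ vanishes outside a rectangle whose sides have means at most $\ell+1/n\le2\ell$ and $2\ell'$. By Markov's inequality, $\int\widehat\psi\psi\dd\lambda\ge\ell\ell'/8$ and $\int\widehat\psi^2\dd\lambda\le C\ell\ell'$ with probability at least $1-\min(\alpha,\beta)/2$, under both hypotheses.

From $n$ further couples form the rank statistic $W=\sum_l\{\widehat\psi(U_l,V_l)-\widehat\psi(U_l,V'_l)\}$. On the event above, its conditional variance is at most $Cn\ell\ell'$. Its conditional mean is zero under $H_0$ and at least $n\epsilon\ell\ell'/8$ under the alternative. By Chebyshev's inequality, rejecting when $W>n\epsilon\ell\ell'/16$ has level $\alpha$ and power at least $1-\beta$. \qed

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

Take case (A) of Example~\ref{ex} with independent uniform signs. For sign patterns $s,s'$ we have $\int\psi_s\psi_{s'}\dd\lambda=\langle s,s'\rangle/(4K^2)$. The likelihood ratio of the resulting mixture of $N$-samples with respect to $\lambda^{\otimes N}$ has second moment
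\begin{equation}\label{eq:ingster}
E\Big(1+\frac{\epsilon^2\langle s,s'\rangle}{4K^2}\Big)^N\le\cosh\Big(\frac{N\epsilon^2}{4K^2}\Big)^{K^2}\le\exp\Big(\frac{N^2\epsilon^4}{32K^2}\Big).
\end{equation}
Let $\epsilon=1/K$ and $N=\lfloor cK^3\rfloor$ with $c$ small. Then the total variation distance between the mixture and $\lambda^{\otimes N}$ is below $(1-\alpha-\beta)/2$. For large $K$, the average power of $T$ is thus less than $1-\beta$. Hence $N_T(F)>N$ for some sign pattern, while $N^*(F)\le CK^2$. \qed

\subsection{Proof of Proposition~\ref{prop:compare}}

For a box $B$, let $3B$ be the concentric box with tripled sides.

\begin{lemma}\label{lem:sand}
Let $r\in\{1,2\}$, and let $P$ be a probability measure on $(0,1]^r$, with uniform margins if $r=2$. Let $\lambda$ be Lebesgue measure on $(0,1]^r$, and let $\Delta$ be the distribution function of $\nu=P-\lambda$, which vanishes outside the cube. If a dyadic box $B$ is partitioned into dyadic boxes $Q$ that are translates of each other, then
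\[
\sum_Q\nu(Q)^2\le C\big[\{\lambda(B)E_B\}^{1/2}+E_B/\lambda(B)\big],\qquad E_B\equiv\int_{3B}\Delta^2\dd\lambda .
\]
\end{lemma}
\begin{proof}
It suffices to prove the bound $C\{\theta\lambda(B)+E_B/\theta\}$ for every power of two $\theta\le\lambda(B)$, and then to optimize.

Suppose $\lambda(Q)\ge\theta$, and let $\rho=\{\theta/\lambda(Q)\}^{1/2}/2$. Obtain $Q^+$ and $Q^-$ by moving each face of $Q$ outward and inward, respectively, by an independent uniform fraction in $[0,\rho]$ of the side length. Since $P$ is nonnegative,
\[
\nu(Q^-)-C\rho\lambda(Q)\le\nu(Q)\le\nu(Q^+)+C\rho\lambda(Q).
\]
Each $\nu(Q^\pm)$ is a signed sum of values of $\Delta$ at corners. Each corner is uniform on a subset of $3Q$ of volume $\rho^r\lambda(Q)\ge\theta/4$. Averaging gives $\nu(Q)^2\le C\{\theta\lambda(Q)+E_Q/\theta\}$, and we sum over $Q$.

If $\lambda(Q)<\theta$, merge the $Q$ into dyadic boxes $Q^*\subset B$ of a common shape and volume $\theta$. Then use $\sum_{Q\subset Q^*}\nu(Q)^2\le2\nu(Q^*)^2+8\theta^2$ and the first case.
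\end{proof}

Fix $j,j'\le3p$. The rectangles $B$ in \eqref{eq:S} have sides $\ell,\ell'\ge1/n$, and $S_{p,j,j'}=\sum_Bs_B^2/\lambda(B)$.

(i) Let $\nu_u$ have distribution function $G_p(u,\cdot)$. For $I$ of level $j$, we have $\nu(I\times I')^2\le|I|\int_I\nu_u(I')^2\dd u$ and $|I|^2\le\ell/n$. Apply Lemma~\ref{lem:sand} with $r=1$ for each $u$, and integrate using Cauchy--Schwarz. With $\xi_B=\int_{3B}G_p^2\dd\lambda$, this gives
\[
s_B\le C(\ell/n)^{1/2}\big\{(\ell\ell'\xi_B)^{1/2}+\xi_B/\ell'\big\}.
\]
Thus $s_B^2/\lambda(B)\le C(\xi_B/n+n^2\xi_B^2)$. Since $\sum_B\xi_B\le C\xi^{(p)}$, the claim follows.

(ii) Call a rectangle \emph{heavy} if its $P$-mass exceeds twice its area. If $B$ is not heavy, then $s_B\le(P+\lambda)(B)^2\le9\lambda(B)^2$. Use this when $E_B\ge\lambda(B)^3$, and Lemma~\ref{lem:sand} otherwise. In both cases $s_B^2\le C\lambda(B)E_B$. These rectangles therefore contribute at most $C\sum_BE_B\le CR$. If $F\in\Fb$, no rectangle is heavy.

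In general, join the unit square to $\cQ_{i,i'}$ by a chain of at most $2p$ refinements, each halving all rectangles in one direction. Every heavy $B$ lies in a largest heavy rectangle $B^*$ of the chain. The unit square is not heavy, so $B^*$ has a parent that is not heavy. Hence $\nu(B^*)\ge\lambda(B^*)\ge P(B^*)/4$. Lemma~\ref{lem:sand} with the trivial partition of $B^*$ gives $P(B^*)^3\le CE_{B^*}$. Consequently,
\[
\sum_{B\text{ heavy}}s_B^2/\lambda(B)\le Cn^2\sum_{B^*}P(B^*)^4\le Cn^2\sum_{B^*}E_{B^*}^{4/3}\le Cpn^2R^{4/3}.
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:old} and Remark~\ref{rmk:comb}}\label{sec:pfold}

Let $n=2^p$ be as in \eqref{eq:key}, and let $N$ be the sample size of the test under study.

{\bf Upper bound for $T^\xi$.}
By \eqref{eq:key} and Proposition~\ref{prop:compare}(i), $\xi^{(p)}\ge cn^{-3}p^{-C}$. We claim that
\begin{equation}\label{eq:mean}
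E\xi_N\ge\xi^{(p)}-CN^{-1/2}\qquad\text{for }N\ge n^6 .
\end{equation}
By the Dvoretzky--Kiefer--Wolfowitz inequality, replacing each $r_i/N$ by the corresponding $V$ changes $E\xi_N$ by $O(N^{-1/2})$. If $V,V'$ are independent with the conditional laws given $U=u$ and $U=u'$, then
\[
E|V-V'|=\frac13+\int_0^1(1-2v)\{G(u,v)+G(u',v)\}\dd v-2\int_0^1G(u,v)G(u',v)\dd v .
\]
Since $\int G(u,v)\dd u=0$, the linear terms contribute $O(1/N)$ to $E\xi_N$.

Consecutive order statistics occur at $u<u'$ with intensity $N(N-1)(1-u'+u)^{N-2}$. The densities $(N-1)(1-t)_+^{N-2}$ and $Ne^{-Nt}$ on $t>0$ are at $L^1$ distance $O(1/N)$. Let $\mathcal K$ be convolution with $(N/2)e^{-N|t|}$ on $L^2(\mathbb R)$, and extend $G$ by zero. Then
\[
E\xi_N=6\int_0^1\big\langle G(\cdot,v),\mathcal KG(\cdot,v)\big\rangle\dd v+O(N^{-1/2}).
\]
The Fourier multiplier of $\mathcal K$ lies in $[0,1]$, so $\langle G,\mathcal KG\rangle\ge\|\mathcal KG\|^2$. As $|G|\le1$, the averages of $\mathcal KG$ and $G$ over an interval of length $n^{-3}$ differ by at most $2n^3/N\le2N^{-1/2}$. Jensen's inequality now gives \eqref{eq:mean}.

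Changing one observation changes $\xi_N$ by $O(1/N)$, so $\var(\xi_N)\le C/N$ by the Efron--Stein inequality. Chebyshev's inequality yields $N_{T^\xi}(F)\le Cn^6p^C$.

{\bf Upper bounds for $T^D$, $T^R$, and $T^{\tau^*}$.}
The first Hoeffding projections of $D_N$ and $R_N$ are constant multiples of the influence functions of $D$ and $R$. At the point $(u,v)$ these are
\[
2\int\Delta\,a_{u,v}\dd P+\Delta(u,v)^2-D,\qquad
2\int\Delta\,a_{u,v}\dd\lambda+\int_0^1\{\Delta(u,t)^2+\Delta(t,v)^2\}\dd t-2R .
\]
Here $a_{u,v}$ is the influence function of $\Delta$, which is bounded by $3$. Since $|\Delta|\le1$, the two expressions have second moments at most $CD$ and $CR$. Hoeffding's variance formula and $\tau_N^*=12D_N+24R_N$ give
\[
\var(\mu_N)\le C(\mu/N+N^{-2}),\qquad\mu\in\{D,R,\tau^*\}.
\]
Therefore $N_{T^\mu}(F)\le C/\mu$. By \eqref{eq:key} and Proposition~\ref{prop:compare}(ii), $R\ge cn^{-9/2}p^{-C}$ on $\Fc$ and $R\ge cn^{-4}p^{-C}$ on $\Fb$. The upper bounds follow, because $\tau^*\ge24R$ always and $D\ge R/2$ on $\Fb$.

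{\bf Lower bounds for $T^D$, $T^R$, and $T^{\tau^*}$.}
Take case (B) of Example~\ref{ex} and $N=\lfloor K^\gamma\rfloor$, with $0<\gamma<16$ and $K\to\infty$. Then $N\mu\to0$. Couple each observation with one from $\lambda$ so that they differ with probability at most $K^{-4}$. Let $\mu_N^0$ be the coefficient of the second sample.

The difference $\mu_N-\mu_N^0$ is a U-statistic in the coupled observations, with mean $\mu$. Its kernel has variance at most $CK^{-4}$. Its first projection has variance at most $C\mu$, because $\mu_N^0$ is degenerate. Hence
\[
E(N\mu_N-N\mu_N^0)^2\le(N\mu)^2+C(N\mu+K^{-4})\to0 .
\]
The limiting null distribution is continuous, so the power tends to $\alpha<1-\beta$. Thus $N_{T^\mu}>K^\gamma$ for large $K$, while $N^*\le CK^4$. This gives $\kappa(T^\mu;\Fb)\ge4$.

{\bf Lower bound for $T^\xi$.}
We use the following special case of Theorem~2.1 of \citet{ADN}. Consider a triangular array of samples from copula densities such that $\xi\to0$ and $u\mapsto G(u,v)$ is $1$-Lipschitz for every $v$. Then $N^{1/2}(\xi_N-\xi)\to N(0,2/5)$ in distribution.

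In cases (B) and (C) the Lipschitz constant is at most $w'/w\le1$. In case (C), take $N=\lfloor K^\gamma\rfloor$ with $0<\gamma<6$. Then $N^{1/2}\xi\to0$, and the power tends to $\alpha$. Since $N^*\le CK$, we get $\kappa(T^\xi;\Fb)\ge6$.

Finally, case (B) is symmetric in the two coordinates and has $N^{1/2}\xi\to0$ for $N\le K^{16}$. Together with the lower bounds for $T^D$, $T^R$, and $T^{\tau^*}$, this proves Remark~\ref{rmk:comb}. \qed

\end{document}
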